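\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Det}{Det}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tx}{\widetilde{x}}

\begin{document}

\title[]{On the Rubin-Stark conjecture\\ and zeta elements for $\GG_m$}
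\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burns, Kurihara and Sano showed that the equivariant Tamagawa number conjecture for $\GG_m$ implies a refinement of the congruences of Mazur, Rubin and Sano, and also a formula for the Fitting ideals of Selmer groups. We show that their hypothesis can be replaced by the Rubin-Stark conjecture, which is needed even to state the congruences. More precisely, when asserted for all abelian extensions of number fields, these four conjectures are equivalent over $\ZZ$, and they all follow from a weak form of the Rubin-Stark conjecture. No prime is inverted, and there is no condition on real places, roots of unity, $\mu$-invariants or trivial zeroes. We also prove that over a fixed totally imaginary base field the congruences are equivalent to the Tamagawa number conjecture.
\end{abstract}

\maketitle

\section{Introduction}

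The integral refinements of Stark's conjecture for abelian extensions are usually arranged in order of strength. Near the bottom is Rubin's conjecture \cite{R}, which only bounds the denominators of certain elements built from derivatives of $L$-series. At the top is the equivariant Tamagawa number conjecture \cite{BF}, from which Burns, Kurihara and Sano derived in \cite{BKS} precise congruences for these elements and formulas for Fitting ideals. In this article we show that, once the base field is allowed to vary, all of these conjectures have the same strength.

\subsection{}
We use the notation of \cite{BKS}, and the numbering of its version of July 2014. Let $F/E$ be a finite abelian extension of number fields with group $G$. Let $S$ be a finite set of places of $E$ containing the archimedean and the ramified places, and $V\subsetneq S$ a set of $r$ places that split completely in $F$. For a finite set of places $T$ disjoint from $S$, the Rubin-Stark element
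\[ \epsilon^V_{F/E,S,T}\in\RR{\bigwedge}^r_G\mathcal{O}^\times_{F,S} \]
is the element that the Dirichlet regulator sends to $\theta^{(r)}_{F/E,S,T}\bigwedge_{v\in V}(w_v-w_0)$. Here $\theta^{(r)}_{F/E,S,T}$ is the $r$-th Taylor coefficient at $0$ of the equivariant $L$-function, $w_v$ is a place above $v$, and $w_0$ is a place above $S\setminus V$. We omit $T$ when it is empty.

The Rubin-Stark conjecture asserts that, if $\mathcal{O}^\times_{F,S,T}$ is torsion-free, then $\Phi(\epsilon^V_{F/E,S,T})\in\ZZ[G]$ for every $\Phi$ in $\bigwedge^r_G\Hom_G(\mathcal{O}^\times_{F,S,T},\ZZ[G])$. Granting this, the conjecture ${\rm MRS}(F/L/E,S,T)$ of \cite[Conj. 5.4]{BKS} predicts congruences between the elements for $F$ and for an intermediate field $L$. It refines conjectures of Mazur and Rubin \cite{MR} and of Sano \cite{Sa}, and is recalled in \S\ref{rs section}. The leading term conjecture ${\rm LTC}(F/E)$ asserts that the zeta element $z_{F/E,S,T}$ is a basis of the determinant of the Weil-\'etale complex $R\Gamma_T((\mathcal{O}_{F,S})_{\mathcal W},\GG_m)$. It is equivalent to the equivariant Tamagawa number conjecture for $(h^0({\rm Spec}\,F),\ZZ[G])$.

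The first main result of \cite{BKS} is that LTC implies MRS. To state our improvement we write $\cF(k)$ for the set of finite extensions of a number field $k$ whose Galois closure over $k$ is solvable.

\begin{theorem}\label{MT1}
Let $k$ be any number field. The following assertions are equivalent, where each is made for all finite abelian extensions $F/E$ with $E\in\cF(k)$ and all admissible choices of the remaining data.
\begin{itemize}
\item[(i)] There is an integer $a\ge0$, independent of the data, such that
\[ \Ann_G(\mu(F))^a\cdot\Phi(\epsilon^V_{F/E,S})\subset\ZZ[G]\quad\text{for all }\Phi\in{\bigwedge}^r_G\Hom_G(\mathcal{O}^\times_{F,S},\ZZ[G]) \]
whenever $V$ contains all archimedean places of $E$.
\item[(ii)] The Rubin-Stark conjecture is valid.
\item[(iii)] The Rubin-Stark conjecture and ${\rm MRS}(F/L/E,S,T)$ are valid.
\item[(iv)] The elements $\Phi(\epsilon^V_{F/E,S,T})$, for $\Phi\in\bigwedge^r_G\Hom_G(\mathcal{O}^\times_{F,S,T},\ZZ[G])$, form the ideal $\Fitt^r_G(\mathcal{S}^{\rm tr}_{S,T}(\GG_{m/F}))$ of the transposed Selmer group.
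\item[(v)] ${\rm LTC}(F/E)$ is valid.
\end{itemize}
\end{theorem}

The new implication is from (i) to (v). Taking $k=\QQ$, it shows that the Rubin-Stark conjecture for number fields is equivalent to the equivariant Tamagawa number conjecture at $s=0$ for abelian extensions of number fields. In particular, the conclusions of \cite[Th. 1.1, 1.5 and 1.10]{BKS} are consequences of the Rubin-Stark conjecture.

\begin{remark}
Popescu \cite{P} has proposed a weakening of Rubin's conjecture. For $r\ge 1$ and $n=|\mu(F)|$, it predicts that $n\Psi(\epsilon^V_{F/E,S})$ is, for every $\Psi$ in $\bigwedge^{r-1}_G\Hom_G(\mathcal{O}^\times_{F,S},\ZZ[G])$, represented by an $S$-unit $u$ with $F(u^{1/n})/E$ abelian. This implies (i) with $a=1$, by \cite[Chap. IV, Prop. 1.2]{T}. Popescu's conjecture may therefore be added to the list.
\end{remark}

\subsection{}
We say that an extension is \emph{unramified at infinity} if all places above real places are real. Assertion (i) concerns only such extensions. When real places ramify, the $2$-part of LTC includes congruences between characters of different signatures, whose $L$-series have different orders of vanishing. Our second result shows that these congruences are automatic.

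\begin{theorem}\label{MT2}
Let $k$ be a number field and $p$ a prime. If the $p$-part of ${\rm LTC}(F/E)$ is valid for all abelian extensions $F/E$ with $E\in\cF(k)$ that are unramified at infinity, then it is valid for all abelian extensions $F/E$ with $E\in\cF(k)$.
\end{theorem}

Although the statement concerns only abelian extensions, its proof uses non-abelian Artin representations.

\subsection{}
If the congruences are assumed, then for most purposes one need not change the base field.

\begin{theorem}\label{MT3}
Let $k$ be a number field. Assume the Rubin-Stark conjecture and ${\rm MRS}(K/L/k,S,T)$ for all finite abelian extensions $K/k$ and all $L,S,T$. Then ${\rm LTC}(K/k)$ is valid whenever $K/k$ is unramified at infinity, and is valid after inverting $2$ in all cases.
\end{theorem}

For totally imaginary $k$ this is a full converse to \cite[Th. 1.1]{BKS}, for the family of all abelian extensions of $k$.

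\begin{remark}\label{sharp}
The conjectures over $k$ alone cannot detect the whole $2$-part of LTC. Suppose that $k$ has real places $v_1\ne v_2$, with complex conjugations $c_1,c_2$, and change the sign of the leading term of the $L$-series of each character that is odd at both. This multiplies $\epsilon^V_{K/k,S,T}$ by $-1$ if both places ramify in $K$, and fixes it otherwise. It preserves (i)--(iv) for $E=k$: if only the element for $K$ changes sign in a congruence, then the other side of the congruence is killed by $2$. However, it multiplies the zeta element by $1-\frac12(1-c_1)(1-c_2)$, which is in general not integral. This is the reason for varying the base field in Theorem \ref{MT1}.
\end{remark}

\subsection{}
That LTC implies the Rubin-Stark conjecture was first proved by Burns \cite{B2}. Buckingham \cite{Bu} obtained a converse for certain biquadratic extensions. Partial converses to \cite[Th. 1.1]{BKS} are given in \cite[Th. 1.16]{BKS} and in \cite{BKS2}. The first concerns minus parts, and assumes the vanishing of a $\mu$-invariant and Gross's order of vanishing conjecture. The second assumes a main conjecture and a finiteness conjecture of Gross. Theorem \ref{MT3} needs none of these.

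The closest work is that of Bullach, Burns, Daoud and Seo \cite{BBDS}, who proposed a strategy for deriving LTC from the Rubin-Stark conjecture by means of higher rank Kolyvagin systems. Bullach and Burns \cite{BB} obtain $p$-components of LTC in this way, and for imaginary quadratic base fields they prove it unconditionally at all $p>3$. They use only the Rubin-Stark Euler system over one base field, so their results are not contained in ours. We use more instances of Rubin's conjecture, and in return obtain the full conjecture over $\ZZ$, with no use of Kolyvagin derivatives.

Several ideas below are borrowed. The device of adding split places to $V$ so as to generate the class group is due to Rubin \cite[\S5]{R}. The idea of removing Euler factors by passing to auxiliary abelian extensions comes from the proofs of the minus part of LTC in \cite{BBDS} and, including the prime $2$, by Dasgupta, Kakde and Silliman in \cite{DKS}. The use of the class number formula to turn a divisibility into an equality is standard. Representations induced from both a real and an imaginary quadratic field were applied to Stark's conjecture by Shintani \cite{Sh}.

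We stress that our theorems are implications between conjectures for families of abelian extensions. They prove no new case of Stark's conjecture, and we do not claim that the Rubin-Stark conjecture for a single extension implies LTC for that extension.

\subsection{}
We fix a prime $p$ and an isomorphism $\CC\simeq\CC_p$. The absolute Galois group of $E$ is $G_E$. A \emph{character of $E$} is a continuous homomorphism $\chi:G_E\to\CC^\times$, and so has finite order. We write $E_\chi$ for the field that it cuts out, $\chi_v$ for its restriction to a decomposition group at $v$, and $\chi|_{E'}$ for its restriction to $G_{E'}$. If $v$ is real, then $c_v$ is a complex conjugation at $v$. The \emph{signature} of $\chi$ is the set of real $v$ with $\chi(c_v)=-1$, and $\chi$ is \emph{even} if this set is empty. We call $\chi$ \emph{quadratic} if $\chi^2=1$. Every set of real places is the signature of a non-trivial quadratic character.

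We write $Y_{F,\Sigma}$ for the free abelian group on the places of $F$ above $\Sigma$, and $X_{F,\Sigma}$ for its augmentation kernel. The zeroth Fitting ideal is denoted by $\Fitt$. `Almost all' means all but finitely many.

We use the Grunwald-Wang theorem \cite[Chap. X, Th. 5]{AT} in the following form. Local characters of $p$-power order, given at finitely many places of $E$, are the components of a character of $E$ of $p$-power order. If they all have order dividing $p$, then this character can be chosen to have order dividing $p$.

\section{Zeta elements and the leading term conjecture}

In this section we encode the possible failure of LTC, for all extensions at once, in a single function $x$ on Artin characters. Nothing here is conditional.

\subsection{The function $x$}
Let $F/E$ be a finite Galois extension with group $G$, and $R(G)$ the ring of virtual characters of $G$. Each $u\in\ZZ_p[G]^\times$ defines a homomorphism $\Det(u):\rho\mapsto\det\rho(u)$, and
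\[ K_0(\ZZ_p[G],\CC_p[G])\simeq\Hom(R(G),\CC_p^\times)/\Det(\ZZ_p[G]^\times). \]
Let $\Omega(F/E)$ be the image in this group of the element $T\Omega(h^0({\rm Spec}\,F),\ZZ[G])$ of Burns and Flach. We need three of its properties.
\begin{itemize}
\item[(A)] If $H$ is a subgroup of $G$, then composition with $\Ind_H^G$ sends $\Omega(F/E)$ to $\Omega(F/F^H)$. If $H$ is normal, then composition with inflation sends it to $\Omega(F^H/E)$. See \cite[Prop. 4.1]{BF} and \cite[\S2]{B1}.
\item[(B)] Suppose that $G$ is abelian, and write $z_{F/E,S,T}=y\cdot b$, where $y\in\CC_p[G]^\times$ and $b$ is a $\ZZ_p[G]$-basis of $\ZZ_p\otimes\det_G R\Gamma_T((\mathcal{O}_{F,S})_{\mathcal W},\GG_m)$. Then $\chi\mapsto\chi(y)$ represents $\Omega(F/E)$, for any $S$ and $T$. See the description by Tate sequences in \cite[\S2]{B1} and the proof of \cite[Prop. 3.4]{BKS}.
\item[(C)] $\Omega(E/E)$ is trivial. This is the analytic class number formula.
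\end{itemize}
The normalizations of $\Omega$ in the literature differ by inversion and by passage to contragredient characters. Neither operation affects (A) or (C), and we choose the normalization for which (B) holds.

\begin{lemma}
There is a homomorphism $x$ from the group of virtual Artin characters of $G_k$ to $\CC_p^\times$ whose restriction to $R(\Gal(F/k))$ represents $\Omega(F/k)$ for every finite Galois extension $F/k$.
\end{lemma}

\begin{proof}
Take a cofinal chain of Galois extensions $F_n/k$, with groups $G_n$. Given a representative $x_n$ of $\Omega(F_n/k)$, any representative of $\Omega(F_{n+1}/k)$ restricts on $R(G_n)$ to $x_n\Det(u)$ for some $u$, by (A). The map $\ZZ_p[G_{n+1}]^\times\to\ZZ_p[G_n]^\times$ is surjective because the rings are semi-local. Hence some representative $x_{n+1}$ extends $x_n$.
\end{proof}

We fix such an $x$. For a finite extension $E/k$ and a virtual character $\rho$ of $G_E$ we set $x(\rho):=x(\Ind_{G_E}^{G_k}\rho)$. Thus $x$ is invariant under induction, and $x(1_E)\in\ZZ_p^\times$ for the trivial character $1_E$ of any $E$. If $F/E$ is abelian with group $G$, then we define
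\[ x_{F/E}:=\sum_{\chi\in\widehat G}x(\chi)e_\chi\in\CC_p[G]^\times. \]
These elements are compatible under projection as $F$ varies, and $x_{F/E}$ represents $\Omega(F/E)$. By the \emph{$p$-part} of ${\rm LTC}(F/E)$ we mean the assertion that $x_{F/E}\in\ZZ_p[G]^\times$. As usual, ${\rm LTC}(F/E)$ is valid if and only if this holds for all $p$ and all isomorphisms $\CC\simeq\CC_p$.

\begin{lemma}\label{unit}
If $x_{F/E}\in\ZZ_p[G]$, then $x_{F/E}\in\ZZ_p[G]^\times$.
\end{lemma}

\begin{proof}
Its norm to $\ZZ_p$ is $\prod_\chi x(\chi)=x(1_F)$, which is a unit.
\end{proof}

\subsection{Rubin-Stark elements}\label{rs section}
Let $F/E,S,T,V$ be as in the Introduction, with $\mathcal{O}^\times_{F,S,T}$ torsion-free. Let $L$ be an intermediate field, and $V'$ a set of $r'$ places that split completely in $L$, with $V\subset V'\subsetneq S$. Put $H=\Gal(F/L)$ and $W=V'\setminus V$. Let $I_H$ and $\mathcal{J}_W$ be the ideals of $\ZZ[G]$ generated by the augmentation ideal $I(H)$ and by $\prod_{v\in W}I(G_v)$.

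For each $\Phi$ in $\bigwedge^r_G\Hom_G(\mathcal{O}^\times_{F,S,T},\ZZ[G])$ the reciprocity maps at $W$ define a homomorphism of $G$-modules on Rubin's lattice
\[ R_\Phi:=(-1)^{r(r'-r)}\Phi^H\circ{\rm Rec}_W:\ {\bigcap}^{r'}_{G/H}\mathcal{O}^\times_{L,S,T}\longrightarrow\mathcal{J}_W/I_H\mathcal{J}_W. \]
By \cite[Th. 5.10]{BKS}, the conjecture MRS is equivalent to the congruences
\begin{equation}\label{mrs}
\Phi(\epsilon^V_{F/E,S,T})\equiv R_\Phi(\epsilon^{V'}_{L/E,S,T})\pmod{I_H\mathcal{J}_W}.
\end{equation}
We need the results of \cite{BKS} in the following unconditional form.

\begin{proposition}\label{bks}
The elements $\eta_F:=x_{F/E}^{-1}\epsilon^V_{F/E,S,T}$ and $\eta_L:=x_{L/E}^{-1}\epsilon^{V'}_{L/E,S,T}$ lie in the $p$-completions of the respective Rubin lattices. The elements $\Phi(\eta_F)$ generate $\ZZ_p\otimes\Fitt^r_G(\mathcal{S}^{\rm tr}_{S,T}(\GG_{m/F}))$, and satisfy
\[ \Phi(\eta_F)\equiv R_\Phi(\eta_L)\pmod{\ZZ_p\otimes I_H\mathcal{J}_W}. \]
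\end{proposition}

\begin{proof}
By \cite[\S5.4]{BKS} the $p$-completed Weil-\'etale complex is represented by an endomorphism $\psi=(\psi_1,\dots,\psi_d)$ of $P=\ZZ_p[G]^d$. Regard the zeta element as an element $z$ of $\CC_p\bigwedge^dP$. The proofs of \cite[Th. 5.13, Cor. 5.14]{BKS} establish the formulas
\[ \epsilon^V_{F/E,S,T}=\pm\big({\bigwedge}_{i>r}\psi_i\big)(z),\qquad
\epsilon^{V'}_{L/E,S,T}=\pm\big({\bigwedge}_{i>r'}\psi^H_i\big)({\rm N}^d_Hz) \]
one character at a time, from the definitions. Hence $\eta_F$ and $\eta_L$ are given by the same formulas with $z$ replaced by $x_{F/E}^{-1}z$, which is a basis of $\bigwedge^dP$. The proofs of \cite[Th. 5.10, 5.13, 5.15 and 7.5]{BKS} derive the stated properties from these formulas, and use LTC only to know that the element inserted in them is a basis.
\end{proof}

\section{Preliminaries concerning Fitting ideals}

In this section we translate assertion (i) of Theorem \ref{MT1} into a bound on the denominator of $x_{F/E}$ that does not involve class groups.

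\begin{lemma}\label{fitt}
Let $R$ be a commutative noetherian ring and $N\subset M$ finitely generated $R$-modules.
\begin{itemize}
\item[(i)] $\Fitt(M/N)$ annihilates the cokernel of $\bigwedge^rN\to\bigwedge^rM$.
\item[(ii)] If $M/N\simeq R/\mathfrak a$ and $\mathfrak a$ is generated by $s$ elements, then $\alpha^s\Fitt(M)\subset\Fitt(N)$ for every $\alpha\in\mathfrak a$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), choose a surjection $R^n\to M$. The ideal $\Fitt(M/N)$ is generated by the determinants of the $n\times n$ matrices $A$ whose columns map into $N$. By Laplace expansion, $\det A$ annihilates the cokernel of $\bigwedge^rA$.

For (ii), write $\mathfrak a=(\alpha_1,\dots,\alpha_s)$. Choose generators $m_0,\dots,m_n$ of $M$ such that $m_0$ maps to $1\in R/\mathfrak a$ and the others lie in $N$. Then $N$ is generated by $e_0=\alpha m_0$, by $e_j=\alpha_jm_0$ for $1\le j\le s$, and by $m_1,\dots,m_n$. In any relation $\sum_ib_im_i=0$ one has $b_0=\sum_{j\ge1}t_j\alpha_j$ for some $t_j$, and this gives a relation $\sum_{j\ge1}t_je_j+\sum_{i\ge1}b_im_i=0$ in $N$.

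Let $B$ be a square matrix whose rows are $n+1$ relations for $M$. The $s$ relations $\alpha e_j-\alpha_je_0=0$ and the relations derived from $B$ form the rows of a square matrix $D$, and $\det D\in\Fitt(N)$. Multiply the $e_0$-column of $D$ by $\alpha$, and add to it $\alpha_j$ times the $e_j$-column for each $j\ge1$. The new column consists of $s$ zeroes followed by the first column of $B$. Hence $\alpha\det D=\pm\alpha^s\det B$.
\end{proof}

Now let $F/E$ be abelian, with group $G$ generated by $s$ elements, and let $\Sigma$ be a finite non-empty set of places of $E$ containing those that ramify. We have $Y_{F,\Sigma}/X_{F,\Sigma}\simeq\ZZ[G]/I(G)$ and $Y_{F,\Sigma}\simeq\bigoplus_{v\in\Sigma}\ZZ[G/G_v]$. Lemma \ref{fitt}(ii) therefore gives
\begin{equation}\label{elements}
(\sigma-1)^s\prod_{v\in\Sigma}(\sigma_v-1)\in\Fitt(X_{F,\Sigma})\qquad(\sigma\in G,\ \sigma_v\in G_v).
\end{equation}

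Choose $T=\{q\}$, with $q$ a finite place outside $\Sigma$ and prime to $|\mu(F)|$. By the Chebotarev density theorem, the ray class group of $F$ modulo $q$ is generated by the places above finitely many places of $E$ that split completely in $F$ and lie outside $\Sigma\cup T$. Let $V$ consist of these and the archimedean places outside $\Sigma$, and put $S=\Sigma\cup V$. We say that such data $(S,T,V)$ are \emph{adapted} to $\Sigma$.

For adapted data the group ${\rm Cl}^T_S(F)$ vanishes, and so
\[ \mathcal{S}^{\rm tr}_{S,T}(\GG_{m/F})=X_{F,S}\simeq X_{F,\Sigma}\oplus\ZZ[G]^r. \]
Proposition \ref{bks} then implies that
\begin{equation}\label{ideal}
\sum_\Phi\ZZ_p[G]\cdot\Phi(\epsilon^V_{F/E,S,T})=x_{F/E}\cdot\Fitt(X_{F,\Sigma})\ZZ_p[G].
\end{equation}

\begin{proposition}\label{bound}
Assume assertion (i) of Theorem \ref{MT1}. Suppose that $E\in\cF(k)$, that $F/E$ is unramified at infinity and that $\Sigma$ consists of finite places. If $\alpha\in\ZZ_p[G]$ annihilates $\mu_{p^\infty}(F)$, then
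\[ \alpha^{a+s+1}\cdot\Fitt(X_{F,\Sigma})\cdot x_{F/E}\subset\ZZ_p[G]. \]
\end{proposition}

\begin{proof}
Choose adapted data, and note that $V$ contains all archimedean places. Put $\delta_T=1-{\rm N}q\cdot{\rm Fr}_q^{-1}$, so that $\epsilon^V_{F/E,S,T}=\delta_T\epsilon^V_{F/E,S}$. The module $B=(\mathcal{O}_F/q)^\times$ is isomorphic to $\ZZ[G]/(\delta_T)$. Since ${\rm Cl}^T_S(F)=0$, there is an exact sequence
\[ 0\to\mathcal{O}^\times_{F,S,T}\to\mathcal{O}^\times_{F,S}/\mu(F)\to B/\mu(F)\to0. \]
Put $M=\Hom_G(\mathcal{O}^\times_{F,S,T},\ZZ[G])$ and $N=\Hom_G(\mathcal{O}^\times_{F,S},\ZZ[G])$. The functor $A^\dagger=\Ext^1_G(A,\ZZ[G])$ vanishes on lattices, and so $M/N\simeq(B/\mu(F))^\dagger$.

On finite modules this functor is Pontryagin duality, with the action of $G$ that preserves annihilators. Hence $M/N$ is the kernel of a surjection from $B^\dagger\simeq\ZZ[G]/(\delta_T)$ to $\mu(F)^\dagger\simeq\ZZ[G]/\Ann_G(\mu(F))$. The ideal $\Ann_G(\mu(F))$ is generated by $s+1$ elements. We now tensor with $\ZZ_p$. Lemma \ref{fitt}(ii) gives $\alpha^{s+1}\delta_T\in\Fitt(M/N)$. By Lemma \ref{fitt}(i), for each $\Phi\in\bigwedge^rM$ there is then an element $\Phi'$ of $\bigwedge^rN$ with image $\alpha^{s+1}\delta_T\Phi$. Thus
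\[ \alpha^{a+s+1}\Phi(\epsilon^V_{F/E,S,T})=\alpha^a\Phi'(\epsilon^V_{F/E,S})\in\ZZ_p[G], \]
and the claim follows from (\ref{ideal}).
\end{proof}

\section{Extensions that are unramified at infinity}\label{even section}

In this section we assume assertion (i) of Theorem \ref{MT1} and prove the following result. All characters in this section are even, and all extensions of $E$ denoted by $F$, $F'$ or $E'$ are unramified at infinity.

\begin{theorem}\label{even}
If $E\in\cF(k)$ and the abelian extension $F/E$ is unramified at infinity, then $x_{F/E}\in\ZZ_p[\Gal(F/E)]^\times$.
\end{theorem}

We first interpolate almost all values of $x$ along a $\ZZ_p$-extension by a meromorphic function. We then show that this function has no poles, and finally that it also interpolates the remaining values.

\subsection{Interpolation}\label{interpolation}

\begin{lemma}\label{tower}
There is a $\ZZ_p$-extension $E_\infty/E$ in which no finite place splits completely and every $p$-adic place ramifies, and such that $\mu_{p^\infty}(FE_\infty)$ is finite for every finite extension $F/E$ that is unramified at infinity.
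\end{lemma}

\begin{proof}
If $E$ has a real place, take the cyclotomic $\ZZ_p$-extension; then $FE_\infty$ has a real place. Otherwise $E$ has a complex place, so there is a homomorphism $\kappa_1:G_E\to\ZZ_p$ that is linearly independent of the homomorphism $\kappa_0$ defining the cyclotomic $\ZZ_p$-extension. Now $\kappa_0$ is non-zero on the decomposition group of each finite place and on the inertia group of each $p$-adic place. The same is therefore true of $\kappa_1+t\kappa_0$ for all but countably many $t\in\ZZ_p$. Such a homomorphism cuts out a field with the required properties, since it is not proportional to $\kappa_0$ on any open subgroup.
\end{proof}

We fix $E_\infty$. Over a finite extension $E'$ of $E$ we always use $E'E_\infty$, which has the same properties. Choose a lift $\gamma$ of a generator of $\Gal(E_\infty/E)$ to the pro-$p$ part of $G_E^{\rm ab}$. For $F/E$ finite abelian put $F_\infty=FE_\infty$, $\cG_F=\Gal(F_\infty/E)$ and $\Delta_F=\Gal(F_\infty/E_\infty)$. Then
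\[ \ZZ_p[[\cG_F]]=\Lambda[\Delta_F],\qquad\Lambda:=\ZZ_p[[\gamma-1]]. \]
Let $\Lambda'$ be obtained from $\Lambda$ by inverting $\gamma^{p^m}-1$ for all $m$.

Let $y\in\Lambda'[\Delta_F]$, and let $\chi$ be a character of $\cG_F$ of finite order. Applying $\chi$ to the elements of $\Delta_F$ turns $y$ into a meromorphic function of $\gamma$. We say that $y$ is \emph{regular} at $\chi$ if this function has no pole at $\chi(\gamma)$, and then denote its value there by $\chi(y)$. By Weierstrass preparation and the equality $\Lambda'\cap\Lambda[1/p]=\Lambda$, an element that is regular at every $\chi$ lies in $\Lambda[\Delta_F]$.

We call $\chi$ \emph{generic} if $\chi_v\ne1$ for every $p$-adic place $v$.

\begin{lemma}\label{mero}
There is a unique $\tx_F\in\Lambda'[\Delta_F]$ with $\chi(\tx_F)=x(\chi)$ for almost all characters $\chi$ of $\cG_F$. These elements are compatible as $F$ varies. If $\chi$ is generic, then $\tx_F$ is regular at $\chi$ and $\chi(\tx_F)=x(\chi)$.
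\end{lemma}

\begin{proof}
Uniqueness follows from Weierstrass preparation, and implies compatibility. Let $\Sigma$ be the set of places that ramify in $F_\infty$, and let $\cG_F$ be topologically generated by $s$ elements. For large $m$ the element $\gamma^{p^m}$ lies in the decomposition group of each $v\in\Sigma$ and acts trivially on $\mu_{p^\infty}(F_\infty)$. By (\ref{elements}) and Proposition \ref{bound}, there is then a power $f$ of $\gamma^{p^m}-1$ such that $fx_{F'/E}$ is integral for every finite subextension $F'/E$ of $F_\infty/E$. We put $\tx_F=f^{-1}\varprojlim fx_{F'/E}$.

For the last claim we may take $F=E_\chi$. Then for each $v\in\Sigma$ there is $\sigma_v$ in the decomposition group with $\chi(\sigma_v)\ne1$. Let $\sigma$ be one of these elements, and put
\[ g=|\mu_{p^\infty}(F_\infty)|^{a+s+1}(\sigma-1)^s\prod_{v\in\Sigma}(\sigma_v-1). \]
As before, $\varprojlim gx_{F'/E}$ lies in $\Lambda[\Delta_F]$. It equals $g\tx_F$ because the two agree at almost all characters. Its value at $\chi$ is $\chi(g)x(\chi)$, and $\chi(g)\ne0$.
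\end{proof}

\subsection{The absence of poles}

\begin{proposition}\label{nopoles}
One has $\tx_F\in\Lambda[\Delta_F]^\times$.
\end{proposition}

\begin{proof}
Let $\pi_F$ be the image of $\tx_F$ in $(\Lambda'/\Lambda)[\Delta_F]$. The module $\Lambda'/\Lambda$ is a union of saturated submodules $f^{-1}\Lambda/\Lambda$, each free of finite rank over $\ZZ_p$. To prove that $\pi_F=0$ it thus suffices to show that it is divisible by every power of $p$.

The residue degrees in $F_\infty/E$ of the $p$-adic places are finite. Let $p^e$ be the $p$-part of their product, and fix $N>e$. Choose an even character $\xi$ of $p$-power order such that $\xi_v$ is unramified of order $p^N$ for every $v\mid p$. If $\chi$ is a character of $\cG_F$ and $v\mid p$, then
\begin{equation}\label{local}
\xi_v^i=\chi_v\quad\Longrightarrow\quad p^{N-e}\mid i,
\end{equation}
because $\chi_v$ is then unramified and so has order dividing the residue degree.

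Put $F'=FE_\xi$, and let $C\subset\Delta_{F'}$ be the kernel of $\xi^{p^{N-e}}$ on $\Gal(F'_\infty/F_\infty)$. By (\ref{local}), the order of the cyclic group $\Gal(F'_\infty/F_\infty)$ is divisible by $p^{N-e}$, and so $|C|=p^{N-e}$. Again by (\ref{local}), every character of $\cG_{F'}$ that is non-trivial on $C$ is generic. Lemma \ref{mero} now shows that $(c-1)\tx_{F'}$ is regular everywhere for each $c\in C$. Hence $\pi_{F'}$ is invariant under $C$. As $C$ maps trivially to $\Delta_F$, the image $\pi_F$ of $\pi_{F'}$ is divisible by $p^{N-e}$. Since $N$ is arbitrary, $\tx_F\in\Lambda[\Delta_F]$.

Let $F_n\subset F_\infty$ be the fixed field of $\gamma^{p^n}$. For large $n$, the product of the integral elements $\chi(\tx_F)$, over all $\chi$ for which $\chi(\gamma)$ has order $p^n$, is the unit $x(1_{F_n})/x(1_{F_{n-1}})$. So each of them is a unit. Every maximal ideal of $\Lambda[\Delta_F]$ contains the kernel of such a $\chi$, and therefore $\tx_F$ is a unit.
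\end{proof}

For an even character $\chi$ of $E$ we can now define
\[ \delta(\chi):=x(\chi)/\chi(\tx_F), \]
where $F$ is any field as above that contains $E_\chi$. We have $\delta(\chi)=1$ if $\chi$ is generic.

\begin{lemma}\label{basechange}
If $E'/E$ is cyclic, then $\delta(\chi|_{E'})=\prod_\theta\delta(\chi\theta)$, where $\theta$ runs over the characters of $\Gal(E'/E)$.
\end{lemma}

\begin{proof}
For each character $\eta$ of $\Gal(E_\infty/E)$ one has $x((\chi\eta)|_{E'})=\prod_\theta x(\chi\eta\theta)$. For almost all $\eta$ the same identity therefore holds for the values of the elements $\tx$ over $E'$ and $E$. Both sides of the latter identity are power series in $\eta(\gamma)-1$ with integral coefficients, so it also holds for $\eta=1$.
\end{proof}

\subsection{The proof of Theorem \ref{even}}
By Proposition \ref{nopoles} it suffices to prove that $\delta(\chi)=1$ for every even character $\chi$ of $E$. We may assume that $\chi_{v_0}=1$ for some $p$-adic place $v_0$. We shall change the base field, without changing $\delta(\chi)$, so that it acquires a large unramified cyclic extension.

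Let $P$ be the set of places at which $\chi$ ramifies, and $p^e$ the $p$-part of the order of $\chi$. Fix a finite place $v_1\notin P$ prime to $p$, and let $n$ be the order of the multiplicative group of the residue field of $E_\chi$ above $v_1$. Now fix $N>e$. Choose an even character $\xi$ of $p$-power order that is unramified of order $p^N$ at each $p$-adic place, and is locally trivial at $v_1$ and at the places in $P$ prime to $p$. Let $Q$ be the set of places at which $\xi$ ramifies.

We construct a tower $E=E_0\subset E_1\subset\cdots$, in which $E_{i+1}$ is cut out by a character $\theta_i$ of $E_i$ of order $p$. We require the local components of $\theta_i$ to be
\begin{itemize}
\item[(a)] trivial at the real places and above $v_1$;
\item[(b)] unramified and non-trivial above $P$;
\item[(c)] ramified at the $p$-adic places that are not above $P$;
\item[(d)] a non-trivial power of $(\xi|_{E_i})_w$ at each place $w$ above $Q$ with $(\xi|_{E_i})_w\ne1$.
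\end{itemize}
These conditions concern disjoint finite sets of places, so $\theta_i$ exists. By (b), $\chi|_{E_i}$ ramifies precisely above $P$, and there are exactly $|P|$ such places. By (b) and (c), $\chi|_{E_i}\theta_i^j$ ramifies at every $p$-adic place for $0<j<p$, and so is generic. Lemma \ref{basechange} thus gives $\delta(\chi|_{E_i})=\delta(\chi)$ for all $i$.

By (d), each step lowers the orders of the non-trivial components of $\xi$ above $Q$. So there is a field $E'$ in the tower over which $\xi':=\xi|_{E'}$ is everywhere unramified. Note that $E'\in\cF(k)$. Put $\chi'=\chi|_{E'}$. We claim that
\begin{equation}\label{support}
\delta(\chi'\xi'^{\,i})=1\qquad\text{unless }p^{N-e}\mid i.
\end{equation}
Indeed, $\chi'\xi'^{\,i}$ ramifies above $P$. A $p$-adic place $v\notin P$ is totally ramified in $E'$, so the unramified character $\chi_v\xi_v^i$ becomes trivial over $E'$ only if it is trivial, and this forces $p^{N-e}\mid i$. The same observation at $v_0$ shows that the order of $\xi'$ is divisible by $p^N$.

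Let $F'=E'_{\chi'}E'_{\xi'}$ and $G=\Gal(F'/E')$. This group has two generators, $F'/E'$ ramifies only above $P$, and $n$ annihilates $\mu_{p^\infty}(F')$ by the conditions at $v_1$. We choose $g\in\ZZ_p[G]$ as follows.
\begin{itemize}
\item If $\chi'=1$, then $F'/E'$ is cyclic and unramified. Let $\Sigma$ consist of one inert finite place, so that $X_{F',\Sigma}=0$, and put $g=n^{a+3}$.
\item If $\chi'\ne1$, let $\Sigma$ consist of the places above $P$ and one more finite place at which $\chi'$ is non-trivial. Put $g=n^{a+3}(\sigma-1)^2\prod_{v\in\Sigma}(\sigma_v-1)$, where $\sigma\in G$ and $\sigma_v\in G_v$ lie outside the kernel of $\chi'$.
\end{itemize}
In both cases $\chi'(g)$ divides $n^{a+3}p^{|P|+3}$, which is independent of $N$. Proposition \ref{bound} shows that $gx_{F'/E'}$ is integral. By Proposition \ref{nopoles} over $E'$, it follows that
\[ y:=g\sum_{\psi\in\widehat G}(\delta(\psi)-1)e_\psi\in\ZZ_p[G]. \]

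Let $A=\Gal(E'_{\xi'}/E')$. Apply to $y$ the homomorphism $\ZZ_p[G]\to\ZZ_p[\chi][A]$ that sends $\tau\in G$ to $\chi'(\tau)$ times the image of $\tau$ in $A$. By (\ref{support}), the result is killed by each character of $A$ that is non-trivial on the subgroup of order $p^{N-e}$. It is therefore invariant under this subgroup, and its augmentation $\chi'(g)(\delta(\chi)-1)$ is divisible by $p^{N-e}$. Since $N$ is arbitrary, $\delta(\chi)=1$. \qed

\section{Congruences between characters of different signatures}

In this section we prove Theorems \ref{MT2} and \ref{MT1}. Until \S\ref{end} we assume the hypothesis of Theorem \ref{MT2}. All base fields belong to $\cF(k)$.

\subsection{The measures attached to a signature}
For a set $W$ of real places of $E$, let $\cA_{E,W}$ be the quotient of $G_E^{\rm ab}$ by the elements $c_v$ with $v\notin W$. For a quadratic character $\lambda$ of $E$, let $x^\lambda_{E,W}$ be the element of the inverse limit of the rings $\CC_p[\Gamma]$, over the finite quotients $\Gamma$ of $\cA_{E,W}$, whose value at each $\chi$ is $x(\chi\lambda)$. We omit $W$ if it is empty and $\lambda$ if it is trivial. Our hypothesis is that $x_E\in\ZZ_p[[\cA_E]]^\times$ for all $E$. We must prove the same for each $x_{E,W}$.

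We write $\iota$ for any map induced by an inclusion of absolute Galois groups. If $\lambda\ne1$ and the signature of $\lambda$ contains $W$, then $E_\lambda$ has no real place above $W$. So there is a map $\iota:\cA_{E_\lambda}\to\cA_{E,W}$, and invariance under induction gives
\begin{equation}\label{norm}
\iota(x_{E_\lambda})=x_{E,W}\cdot x^\lambda_{E,W}.
\end{equation}
Taking $W$ to be empty, we see that $x_E^\lambda\in\ZZ_p[[\cA_E]]^\times$ for every $\lambda$.

From here until the end of \S\ref{indep} we assume that $p=2$. If $\nu$ is a quadratic character of $\cA_{E,W}$, then $x^{\lambda\nu}_{E,W}$ is the image of $x^\lambda_{E,W}$ under the automorphism $g\mapsto\nu(g)g$. On integral elements this automorphism is the identity modulo $2$. In particular,
\[ m(E,\fs):=x_E^\lambda\bmod2\ \in\FF_2[[\cA_E]]^\times \]
depends only on the signature $\fs$ of $\lambda$.

Any character $\psi$ of $E$ can be written as $\lambda\psi_0$, with $\lambda$ quadratic and $\psi_0$ even. Regarding $x_E^\lambda$ as a $\ZZ_2$-valued measure on $\cA_E$, we then have
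\begin{equation}\label{integral}
x(\psi)=\int\psi_0\,dx_E^\lambda.
\end{equation}

\begin{lemma}\label{coeff}
Let $\psi$ be a character of $E$ of signature $\fs$. Let $\pi:G_E\to\Gamma$ be a homomorphism to a finite abelian group that factors through $\cA_E$, and assume that $\psi^2$ is trivial on $\ker\pi$. Define $f=\sum_gf_gg\in\CC_2[\Gamma]$ by $\chi(f)=x(\psi\cdot(\chi\circ\pi))$ for $\chi\in\widehat\Gamma$.

Then $f_g=0$ for $g$ outside the image of $\pi$. For $\sigma\in G_E$, the number $\psi(\sigma)^{-1}f_{\pi(\sigma)}$ lies in $\ZZ_2$, and its reduction is the coefficient of $\pi(\sigma)$ in $\pi(m(E,\fs))$.
\end{lemma}

\begin{proof}
By (\ref{integral}), $f_g$ is the integral of $\psi_0$ against $x^\lambda_E$ over the fibre above $g$. On the fibre above $\pi(\sigma)$ the character $\psi_0$ takes only the values $\pm\psi(\sigma)$.
\end{proof}

\subsection{Two-dimensional representations}

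\begin{proposition}\label{heis}
Let $W$ be a set of real places of $E$, and $v$ a real place outside $W$. Let $\lambda$ and $\nu$ be non-trivial quadratic characters of signatures $W\cup\{v\}$ and $W$. Then there is a place $w$ of $E_\nu$ above $v$ such that
\[ \iota(m(E_\lambda,\emptyset))=\iota(m(E_\nu,\{w\}))\quad\text{in }\FF_2[[\cA_{E,W}]]. \]
\end{proposition}

\begin{proof}
Identify $\Gal(E_\lambda E_\nu/E)$ with a Klein four-group in ${\rm PGL}_2(\CC)$. By a theorem of Tate \cite[\S6]{Se2}, every projective representation of $G_E$ lifts to an Artin representation. We thus obtain an irreducible representation $\rho:G_E\to{\rm GL}_2(\CC)$. The matrix $\rho(\sigma)$ is scalar if $\lambda(\sigma)=\nu(\sigma)=1$, and has trace zero otherwise.

For a real place $u\notin W\cup\{v\}$ we have $\rho(c_u)=\pm1$. After twisting by a quadratic character we may assume that $\rho(c_u)=1$ for all such $u$. For $u\in W\cup\{v\}$ the eigenvalues of $\rho(c_u)$ are $1$ and $-1$. In particular, $\lambda\det\rho$ is even.

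The restrictions of $\rho$ to $E_\lambda$ and to $E_\nu$ are reducible. Hence $\rho$ is induced both from a character $\psi_\lambda$ of $E_\lambda$ and from a character $\psi_\nu$ of $E_\nu$. By the previous paragraph, $\psi_\lambda$ is even, and $\psi_\nu$ has signature $\{w\}$ for one of the two places $w$ above $v$. Comparing eigenvalues gives
\[ \psi_\lambda^2=(\nu\lambda\det\rho)|_{E_\lambda},\qquad\psi_\nu^2=(\lambda\det\rho)|_{E_\nu}. \]

Let $\Gamma$ be any finite quotient of $\cA_{E,W}$ through which $\nu$ and $\lambda\det\rho$ factor. Such quotients are cofinal. Lemma \ref{coeff} applies to $\psi_\lambda$ and to $\psi_\nu$, with the natural maps to $\Gamma$. By invariance under induction, the element $f$ is the same in the two cases: its value at $\chi$ is $x(\rho\otimes\chi)$.

We compare the coefficients of $g\in\Gamma$ on the two sides of the claimed equality. If $\nu(g)=-1$, then $g$ is not in the image of $G_{E_\nu}$. So the coefficient on the right vanishes and $f_g=0$, and hence the coefficient on the left also vanishes. If $\nu(g)=1$, choose a lift $\sigma\in G_E$ of $g$. Multiplying it by $c_v$ if necessary, we can arrange that $\lambda(\sigma)=1$. Then $\rho(\sigma)$ is scalar, so $\psi_\lambda(\sigma)=\psi_\nu(\sigma)$, and the coefficients agree by Lemma \ref{coeff}.
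\end{proof}

\subsection{Changing the sign at one place}\label{indep}

\begin{proposition}\label{sign}
For every real place $v$ of $E$ one has $m(E,\{v\})=m(E,\emptyset)$.
\end{proposition}

\begin{proof}
Put $u(E,v)=m(E,\{v\})/m(E,\emptyset)$, and fix a quadratic character $\lambda$ of signature $\{v\}$. If $\nu\ne1$ is even and quadratic, then (\ref{norm}) gives
\[ \iota(m(E_\lambda,\emptyset))=m(E,\emptyset)m(E,\{v\}),\qquad\iota(m(E_\nu,\emptyset))=m(E,\emptyset)^2. \]
Proposition \ref{heis}, with $W$ empty, therefore shows that $u(E,v)=\iota(u(E_\nu,w))$ for some $w\mid v$.

Let $G=\Gal(F/E)$ be a finite quotient of $\cA_E$, and $G'$ its maximal subgroup of odd order. We apply the last equality along a chain of quadratic extensions from $E$ to $F^{G'}$. It shows that the image of $u(E,v)$ in $\FF_2[G]$ lies in $\FF_2[G']$. This ring is reduced, so it remains to prove that
\begin{equation}\label{residual}
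x(\varphi\lambda)\equiv x(\varphi)\pmod{\mathfrak m}
\end{equation}
for every character $\varphi$ of $E$ of odd order, where $\mathfrak m$ is the maximal ideal of the valuation ring of $\CC_2$. This is true for $\varphi=1$, since both sides then lie in $\ZZ_2^\times$. It thus suffices to show that the unit $x(\beta)$ is congruent to $1$, where $\beta$ is the virtual character $(\varphi-1)(\lambda-1)$.

The place $v$ splits completely in $E_\varphi$. Choose $b\in E_\varphi^\times$ that is negative at exactly one place above $v$. Let $M$ be generated over $E_\varphi E_\lambda$ by the square roots of the conjugates of $b$ over $E$. Then $\mathcal H=\Gal(M/E)$ is solvable. A complex conjugation $c\in\mathcal H$ above $v$ negates $\sqrt{\sigma b}$ for exactly one $\sigma\in\Gal(E_\varphi/E)$. An element that commutes with $c$ must fix this conjugate $\sigma b$, and so is trivial on $E_\varphi$. Thus $\varphi$ is trivial on the centralizer of $c$.

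For every prime $\ell$, the characters induced from $\ell$-elementary subgroups span a subgroup of $R(\mathcal H)$ of finite index prime to $\ell$ \cite[Th. 18]{Se1}. Elementary groups are monomial. Using all odd $\ell$, we therefore obtain a relation
\[ 2^t=\sum_in_i\Ind^{\mathcal H}_{H_i}\psi_i, \]
where $n_i\in\ZZ$, each $H_i$ is $\ell$-elementary for some odd $\ell$, and $\psi_i$ has degree one. Consequently $x(\beta)^{2^t}=\prod_ix(\psi_i\cdot\beta|_{H_i})^{n_i}$.

If $H_i$ contains a complex conjugation above $v$, then this involution is central in $H_i$ because $\ell$ is odd. So $\varphi|_{H_i}=1$ and $\beta|_{H_i}=0$. Otherwise $M^{H_i}$ has no real place above $v$, and $\lambda|_{H_i}$ is even. Formula (\ref{integral}) over $M^{H_i}$ then shows that $x(\psi\lambda)$ and $x(\psi)$ are congruent units for every character $\psi$ of $M^{H_i}$. In both cases $x(\psi_i\cdot\beta|_{H_i})\equiv1$ modulo $\mathfrak m$. As the residue field has characteristic $2$, we get $x(\beta)\equiv1$. This proves (\ref{residual}).
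\end{proof}

\subsection{The proof of Theorem \ref{MT2}}
Let $p$ again be arbitrary. We prove by induction on $|W|$ that $x_{E,W}\in\ZZ_p[[\cA_{E,W}]]^\times$. For empty $W$ this is the hypothesis. Assume it for $W$, let $v\notin W$ be real, and choose a quadratic character $\lambda$ of signature $W\cup\{v\}$. The projection and $\lambda$ identify $\cA_{E,W\cup\{v\}}$ with $\cA_{E,W}\times\langle c_v\rangle$, and then
\[ x_{E,W\cup\{v\}}=\tfrac12(x_{E,W}+x^\lambda_{E,W})+\tfrac12(x_{E,W}-x^\lambda_{E,W})\,c_v. \]
By Lemma \ref{unit} we need only show that this element is integral. Now $x^\lambda_{E,W}$ is integral by (\ref{norm}), and this suffices if $p$ is odd.

If $p=2$, choose a quadratic character $\nu\ne1$ of signature $W$. By (\ref{norm}), Proposition \ref{heis}, and Proposition \ref{sign} for $E_\nu$, we have modulo $2$
\[ x_{E,W}x^\lambda_{E,W}\equiv\iota(m(E_\lambda,\emptyset))=\iota(m(E_\nu,\{w\}))=\iota(m(E_\nu,\emptyset))\equiv x_{E,W}x^\nu_{E,W}. \]
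Since $\nu$ is a character of $\cA_{E,W}$, we also have $x^\nu_{E,W}\equiv x_{E,W}$. Hence $x^\lambda_{E,W}\equiv x_{E,W}$ modulo $2$, as required. \qed

\subsection{The proof of Theorem \ref{MT1}}\label{end}
Assertion (v) implies (iii) and (iv) by \cite[Th. 5.11, 5.15 and 7.5]{BKS}, and each of these implies (ii). The ideal $\Ann_G(\mu(F))$ is generated by the elements $1-{\rm N}q\cdot{\rm Fr}_q^{-1}$ with $q\notin S$ prime to $|\mu(F)|$, by \cite[Chap. IV, Lem. 1.1]{T}. So (ii), applied with the sets $T=\{q\}$, implies (i) with $a=1$. Finally, (i) implies (v) by Theorems \ref{even} and \ref{MT2}, applied for every $p$ and every isomorphism $\CC\simeq\CC_p$. \qed

\section{The congruences over a fixed base field}

In this section we prove Theorem \ref{MT3}. We use the notation of \S\ref{interpolation} with $E=k$, but now take $k_\infty$ to be the cyclotomic $\ZZ_p$-extension and allow real places to ramify. Since the Rubin-Stark conjecture is assumed, (\ref{ideal}) gives
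\begin{equation}\label{strong}
\Fitt(X_{F,\Sigma})\cdot x_{F/k}\subset\ZZ_p[\Gal(F/k)]
\end{equation}
for all $F$ and $\Sigma$, and so roots of unity play no role.

\subsection{A reduction}
Fix a set $\fs$ of real places of $k$, which is empty if $p=2$, and put $e_\fs=\prod_{v\in\fs}(1-c_v)/2$. For odd $p$ the decomposition of a group ring according to signatures is integral. By Lemma \ref{unit}, it therefore suffices to show that $e_\fs x_{F/k}$ is integral for each abelian $F/k$ in which the real places outside $\fs$ split.

We repeat the construction of Lemma \ref{mero}, using (\ref{strong}) and taking $\sigma_v=c_v$ in (\ref{elements}) for $v\in\fs$. This gives compatible elements $\tx_F\in e_\fs\Lambda'[\Delta_F]$ with $\chi(\tx_F)=x(\chi)$ for almost all $\chi$ of signature $\fs$. We shall show that $\tx_F$ is regular at every such $\chi$, with value $x(\chi)$. It then lies in $\Lambda[\Delta_F]$ and projects to $e_\fs x_{F/k}$, as required.

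\subsection{The proof of Theorem \ref{MT3}}
Fix $\chi$ of signature $\fs$. We may take $F$ to be $L:=k_\chi$. Let $\Sigma$ consist of the places that ramify in $L_\infty$ and, if $\chi\ne1$, one more finite place at which $\chi$ is non-trivial. Choose $m$ such that $\gamma^{p^m}$ lies in the decomposition group of each $p$-adic place. We define a set $W\subsetneq\Sigma$ of $p$-adic places that split completely in $L$, and an element $g_0\in\Lambda[\Delta_L]$, as follows.
\begin{itemize}
\item If $\chi\ne1$, put $W=\{v\in\Sigma:\chi_v=1\}$ and $g_0=(\sigma-1)^2\prod_{v\in\Sigma\setminus W}(\sigma_v-1)$. Here $\sigma\in\cG_L$, each $\sigma_v$ lies in the decomposition group at $v$, and all of these elements lie outside $\ker\chi$.
\item If $\chi=1$, put $W=\Sigma\setminus\{v_0\}$ for some $v_0\in\Sigma$, and $g_0=(\gamma^{p^m}-1)/(\gamma-1)$.
\end{itemize}
In both cases $\chi(g_0)\ne0$, and $g_0x_{L/k}$ is integral: in the first case by (\ref{elements}) and (\ref{strong}) for the set $\Sigma\setminus W$, and in the second by (C). Let $y\in\Lambda[\Delta_L]$ be a lift of $g_0x_{L/k}$.

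Let $K/L$ be a finite subextension of $L_\infty/L$, with group $H$. Then
\[ g:=g_0(\gamma^{p^m}-1)^{|W|} \]
maps into $\Fitt(X_{K,\Sigma})$. If $\chi\neq 1$ this is (\ref{elements}). If $\chi=1$ it holds because $X_{K,\Sigma}$ is an extension of $Y_{K,W}$ by $X_{K,\{v_0\}}$, which is cyclic and is annihilated by $g_0$.

Choose data $(S,T,V)$ for $K/k$ that are adapted to $\Sigma$, and put $V'=V\cup W$. In the notation of Proposition \ref{bks} we have $g_0\epsilon^{V'}_{L/k,S,T}=y\eta_L$. That proposition and the assumed congruence (\ref{mrs}) give
\[ g_0x_{K/k}\Phi(\eta_K)\equiv R_\Phi(g_0\epsilon^{V'}_{L/k,S,T})=R_\Phi(y\eta_L)\equiv y\,\Phi(\eta_K) \]
modulo $\ZZ_p\otimes I_H\mathcal{J}_W$, for every $\Phi$. The elements $\Phi(\eta_K)$ generate $\ZZ_p\otimes\Fitt(X_{K,\Sigma})$, and $\mathcal{J}_W\subset I_H^{|W|}$. Hence $(g_0x_{K/k}-y)g$ lies in $\ZZ_p\otimes I_H^{|W|+1}$. Passing to the limit over $K$, we find that
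\[ e_\fs(g_0\tx_L-y)g\in I^{|W|+1}, \]
where $I$ is the kernel of $\Lambda[\Delta_L]\to\ZZ_p[\Gal(L/k)]$.

Every element of $I$ vanishes at $\chi$, and $g$ vanishes there to order exactly $|W|$. So $g_0\tx_L-y$ is regular at $\chi$ and vanishes there. As $\chi(y)=\chi(g_0)x(\chi)$ and $\chi(g_0)\ne0$, the element $\tx_L$ is regular at $\chi$ with value $x(\chi)$. This proves Theorem \ref{MT3}. \qed

\end{document}
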